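\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\diam}{\operatorname{diam}}
\def\D{{\cal D}}
\def\cq{\hfill$\square$\medskip}
\def\dem{\vskip 3mm \noindent{\bf Proof.}\hskip10pt}
\def\rem{\noindent{\bf Remark.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Scaling limits of planar maps are homeomorphic images of the
$2$-sphere with every H\"older exponent below $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a.s.\ a homeomorphism from the round sphere onto the
Brownian sphere which is H\"older continuous with every exponent less than
$1/2$, and that no surjection has exponent $1/2$. For the $\gamma$-Liouville
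quantum gravity sphere, of dimension $d_\gamma$, the threshold is
$2/d_\gamma$. The main tool is a deterministic theorem that improves the
regularity of a map on the sphere by a change of variable.
\end{abstract}

\section{Introduction}

Le Gall and Paulin \cite{LP} proved that scaling limits of uniform
$2k$-angulations are almost surely homeomorphic to the sphere $\sphere^2$.
Their homeomorphism comes from Moore's theorem and carries no modulus of
continuity. The purpose of this paper is to determine exactly which H\"older
exponents a homeomorphism from $\sphere^2$ onto such a limit can have.

We begin with some notation. Fix $k\geq2$, let ${\bf m}_n$ be the vertex set of
a uniform rooted planar map with $n$ faces, all of degree $2k$, and let $d_n$
be its graph distance. Let $({\bf m}_\infty,d_\infty)$ be a limit in
distribution of $({\bf m}_n,n^{-1/4}d_n)$ for the Gromov--Hausdorff topology.
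In \cite{LP} this limit was taken along a subsequence. By the work of Le Gall
\cite{L13}, and of Miermont \cite{Mi13} for $k=2$, the whole sequence
converges. Up to a constant factor the limit is the {\it Brownian sphere},
which is also the scaling limit of many other families of maps. Its Hausdorff
dimension is $4$ \cite{L07}.

The unit sphere $\sphere^2\subset\RR^3$ is given the Euclidean distance and the
uniform probability measure $\sigma$. A map $\varphi:(E,d)\to(E',d')$ is
{\it $\alpha$-H\"older} if $d'(\varphi(x),\varphi(y))\leq C\,d(x,y)^\alpha$ for
some finite $C$ and all $x,y$. It is {\it H\"older} if this holds for some
$\alpha>0$. Our main result is the following.

\begin{theorem}\label{main}
The following assertions hold almost surely.
\begin{enumerate}
\item[\rm(i)] There is a homeomorphism
$\varphi:\sphere^2\to({\bf m}_\infty,d_\infty)$ which is $\alpha$-H\"older for
every $\alpha<1/2$.
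\item[\rm(ii)] For every $\alpha<1/2$, there is an $\alpha$-H\"older
homeomorphism from $\sphere^2$ onto $({\bf m}_\infty,d_\infty)$ whose inverse
is H\"older.
\item[\rm(iii)] There is no $\frac12$-H\"older map from $\sphere^2$ onto
$({\bf m}_\infty,d_\infty)$.
\end{enumerate}
\end{theorem}

\rem The strongest earlier result of this kind that we know of concerns the
conformal parametrization. Miller and Sheffield \cite{MS} identified the
Brownian sphere with the $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere,
and showed that the resulting homeomorphism is H\"older in both directions.
Dub\'edat, Falconet, Gwynne, Pfeffer and Sun \cite[Theorem 1.7]{DFGPS} computed
the critical exponent of conformal coordinates, which is
$$\frac{5-2\sqrt6}{6}\approx0.0168 .$$
Theorem \ref{main} replaces this number by the optimal value $1/2$. Exponents
larger than $1/2$ are excluded by the Hausdorff dimension, but (iii) needs a
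separate argument. The exponent we obtain for the inverse in (ii) is small, and
we do not determine the best exponent in that direction.

\medskip
The proof applies to all subcritical LQG spheres, whose definition is recalled
in Section 3.

\begin{theorem}\label{lqg}
Let $\gamma\in\,]0,2[$ and let $d_\gamma$ be the Hausdorff dimension of the
$\gamma$-LQG metric. The three assertions of Theorem \ref{main} hold almost
surely for the unit area $\gamma$-LQG sphere, with $1/2$ replaced by
$2/d_\gamma$.
\end{theorem}

The conformal parametrization has a poor exponent because of rare points where
it oscillates a lot. On average it behaves much better, and we precompose it
with a homeomorphism of $\sphere^2$ that gives each region as much room as its
oscillation requires. For a path, this would be the classical time change that
turns finite $p$-variation into $1/p$-H\"older continuity. On a surface, area
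is not enough: a region must be given room in every direction, and must stay
attached to its neighbors. We subdivide the sphere recursively into squares,
send the bulk of each square to a true square of the required size, and confine
the distortion to very thin collars. The construction is arranged so that a
point which falls in a collar at one scale avoids the collars of many
subsequent scales. This keeps the distortion from accumulating.

Theorem \ref{main} says that the Brownian sphere can be cut up efficiently
along a regular lattice. Let ${\cal G}_N$ be the quadrangulation with $6N^2$
faces obtained by dividing each face of a cube into $N\times N$ squares.

\begin{corollary}\label{grid}
Almost surely, the maps ${\cal G}_N$ can be embedded in ${\bf m}_\infty$ so
that all faces have diameter at most $N^{-1/2+o(1)}$ as $N\to\infty$. Every
covering of ${\bf m}_\infty$ by $6N^2$ sets contains a set of diameter at least
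$N^{-1/2-o(1)}$.
\end{corollary}

Let us mention some further related work. Miermont \cite{Mi08} gave a second
proof of the theorem of \cite{LP} for quadrangulations. Troscheit \cite{Tr}
showed that no homeomorphism between the Brownian sphere and $\sphere^2$ is
quasisymmetric, and Miller and Tian \cite{MT} showed that the conformal
dimension of the Brownian sphere is nevertheless $2$. Recursive square packings
were used by Badger and Schul \cite{BS} to map compact subsets of a cube onto
subsets of metric spaces. We also use such packings, and the additional
difficulty here is to fill the gaps between the squares homeomorphically. The
idea of placing pieces recursively and reconnecting them through the gaps goes
back to the graph layouts of Leiserson \cite{Lei} and Valiant \cite{Val}. For
sharp H\"older surjections from a square onto a cube, see \cite{BP,Sh}.

Section 2 is deterministic and proves the change of variable theorem. In
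Section 3 we state the facts about LQG that we use, and derive the results
above from two lemmas. We also show there that a volume-preserving
homeomorphism cannot have an exponent larger than $1/3$. The two lemmas are
proved in Section 4.

\section{Squares and changes of variable}

Throughout the paper, $B(x,r)$ is an open ball, and $c,C$ are positive finite
constants that may change from line to line. Let $F$ be a continuous map from
$\sphere^2$ into a metric space $(E,d)$. For $q>2$, consider the following
assumption.

\medskip\noindent
$(H_q)$\quad There are $\delta>0$ and $C$ such that, for every $r>0$,
$$\int_{\sphere^2}\big(\diam F(B(x,r))\big)^q\,\sigma(dx)\leq C\,r^{2+\delta}.$$

By itself, $(H_q)$ only guarantees that $F$ is $\delta/q$-H\"older. After a
change of variable, the exponent no longer depends on $\delta$.

\begin{theorem}\label{change}
{\rm(i)} If $(H_q)$ holds, there is a homeomorphism $G$ of $\sphere^2$ such
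that $F\circ G$ is $2/q$-H\"older and $G^{-1}$ is H\"older.

\noindent{\rm(ii)} If $(H_{q_j})$ holds for every term of a sequence $(q_j)$,
there is a homeomorphism $G$ of $\sphere^2$ such that $F\circ G$ is
$2/q_j$-H\"older for every $j$.
\end{theorem}

We work on the boundary $\Sigma$ of the unit cube, with its geodesic distance
written $|x-y|$. Radial projection from the center gives a bi-Lipschitz
homeomorphism $\pi:\Sigma\to\sphere^2$.

Let $6\leq b_1\leq b_2\leq\cdots$ be integers, and set $\ell_0=1$ and
$\ell_n=(b_1\cdots b_n)^{-1}$. Let $\D_n$ be the set of closed squares of side
$\ell_n$ in the regular subdivision of the six faces. A square $S\in\D_{n-1}$
contains $b_n^2$ squares of $\D_n$, its {\it children}. Those that meet
$\partial S$ are its {\it border} children, and the others are its {\it inner}
children. Let $I=[0,1]^2$. We identify each face isometrically with $I$, and
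let $\iota_S:I\to S$ be the bijection of the form $x\mapsto x_0+\ell x$, with
$\ell>0$, in these coordinates. Maps of this form are called homotheties.

Set $\kappa=1/64$. A family of positive numbers $a(T)$, indexed by
$T\in\bigcup_{n\geq1}\D_n$, is {\it admissible} if for every square $S$,
\begin{equation}\label{adm}
\sum_{T\text{ inner child of }S}a(T)^2\leq\kappa^2,\qquad
\sum_{T\text{ border child of }S}a(T)\leq\kappa .
\end{equation}
One should think of $a(T)$ as the size that $T$ requires, relative to its
parent. For $S\in\D_n$ with ancestors $S_0\supset\cdots\supset S_n=S$, we put
$$a^*(S)=a(S_1)\cdots a(S_n).$$

\begin{proposition}\label{construction}
There is a nondecreasing function $\Gamma:\{6,7,\ldots\}\to[1,\infty[$ with the
following property. Suppose that $\Gamma(b_n)=O(\sqrt n)$ and that $a$ is
admissible. Then there are bi-Lipschitz homeomorphisms $H_n$ of $\Sigma$, a
homeomorphism $H$ of $\Sigma$ and a constant $c>0$ such that:
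\begin{enumerate}
\item[\rm(i)] for $n\geq1$ and $S\in\D_n$, both singular values of the
differential of $H_n\circ\iota_S$ are at least $c\,4^{-n}a^*(S)$, almost
everywhere on $I$;
\item[\rm(ii)] $|H_n^{-1}(y)-H^{-1}(y)|\leq\sqrt2\,\ell_n$ for all $n\geq1$ and
$y\in\Sigma$;
\item[\rm(iii)] if the sequence $(b_n)$ is constant, then $H$ is H\"older.
\end{enumerate}
\end{proposition}

\dem
In the first three steps we fix $n\geq1$, write $b=b_n$, and build a
homeomorphism $g_n$ that preserves every square of $\D_{n-1}$. For $T\in\D_n$,
let $\bar a(T)$ be the smallest power of $1/2$ that is at least
$\max(a(T),\kappa/b)$. It lies in $[\kappa/b,\kappa]$, so that for given $b$ it
has finitely many possible values.

\medskip\noindent{\it Step 1: the edges.}
Consider a side of a square of $\D_{n-1}$. It consists of $b$ segments of
length $\ell_n$. The $i$-th segment is a side of two squares of $\D_n$, and we
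let $e_i$ be the larger of the two corresponding values of $\bar a$. These
squares are border children, so (\ref{adm}) gives
$\sum_i e_i\leq2(2\kappa+\kappa)<1/8$. Set
$$u_1=u_b=\frac14,\qquad
u_i=e_i+\frac1{b-2}\Big(\frac12-\sum_{j=2}^{b-1}e_j\Big)\quad(1<i<b).$$
Then $\sum_iu_i=1$ and $e_i\leq u_i\leq1/4$. The {\it profile} of the side is
the homeomorphism of this side that fixes its ends and maps the $i$-th segment
affinely onto a segment of length $u_i\ell_{n-1}$. It does not depend on the
orientation used to number the segments.

\medskip\noindent{\it Step 2: the patterns.}
Let $S\in\D_{n-1}$, and identify $S$ with $I$ through $\iota_S$. We define a
piecewise linear homeomorphism $P_S$ of $I$. On the bottom row
$[0,1]\times[0,1/b]$, set
\begin{equation}\label{row}
P_S(x^1,x^2)=\big(u(x^1),\,b\,x^2/4\big),
\end{equation}
where $u$ is the profile of the bottom side. Use the corresponding formulas
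along the other three sides. They agree on the corner children because
$u_1=u_b=1/4$. Together they map the union of the border children
homeomorphically onto $I\setminus\,]1/4,3/4[^2$.

By (\ref{adm}), the sum of $(2\bar a(T))^2$ over the inner children is at most
$32\kappa^2<1/4$. We can therefore find dyadic subsquares of $[1/4,3/4]^2$ with
sides $2\bar a(T)$ and disjoint interiors, by choosing them in order of
decreasing size. Call the concentric square of half the side the {\it middle}
of a square. We let $P_S$ map the middle of each inner child $T$, by a
homothety, onto the middle of the dyadic square chosen for $T$. This image has
side $\bar a(T)$.

The regions that remain in the source and in the target are polygonal disks
with the same number of holes, with pairwise disjoint boundary curves. The map
already defined between their boundaries is a piecewise linear homeomorphism
that preserves the orientation of each curve. By the classification of
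piecewise linear surfaces, it extends to a piecewise linear homeomorphism
between the two regions. This defines $P_S$.

The construction depends only on the numbers $e_i$ of the four sides and on the
numbers $\bar a(T)$. For given $b$ there are finitely many such data, and we
fix one map $P_S$ for each of them, once and for all. Hence there is a
nondecreasing function $L(b)\geq3$ such that all the maps
$P_S\circ\iota_S^{-1}\circ\iota_T$, with $T$ a child of $S$, are bi-Lipschitz
with constant $L(b)/3$.

\medskip\noindent{\it Step 3: the collars.}
Write $L=L(b)$, and define $\theta=\theta(b)$, $\tau=\tau(b)$ and $\Gamma(b)$
by
$$\theta=\frac1{16L^2},\qquad
\theta\Big(1+\log\frac\theta\tau\Big)=\frac14,\qquad
\Gamma(b)=\frac L\tau .$$
Then $0<\tau<\theta$, and $\Gamma$ is nondecreasing. Let $\rho$ be the
increasing homeomorphism of $[0,1/2]$ that has derivative $\theta/\max(t,\tau)$
for $t<\theta$ and is affine on $[\theta,1/2]$. Note that $\rho(\theta)=1/4$.

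For $x\in I$, let $t(x)$ be the distance from $x$ to $\partial I$. Let $R$ be
the homeomorphism of $I$ that preserves each ray from the center and satisfies
$t(R(x))=\rho(t(x))$. It is the identity on $\partial I$, and it maps
$\{t\geq\theta\}$ onto the middle of $I$ by a homothety. Almost everywhere on
the collar $\{t<\theta\}$,
\begin{equation}\label{collar}
\|\nabla R(x)\|\leq2\rho'(t(x)),\qquad\|(\nabla R(x))^{-1}\|\leq3 .
\end{equation}
To see this, take coordinates $(v,s)$ with origin at the center of $I$, and
consider the sector $|v|<s$. There $R(v,s)=(v\psi(s)/s,\psi(s))$ with
$\psi(s)=1/2-\rho(1/2-s)$, so that
$$\nabla R=\begin{pmatrix}\psi/s&(v/s)(\psi'-\psi/s)\\0&\psi'\end{pmatrix}.$$
On the collar we have $1/2\leq\psi/s\leq1\leq\psi'$, which gives
(\ref{collar}).

For a child $T$ of $S$, define $A_T:I\to I$ by
$$A_T=\begin{cases}
P_S\circ\iota_S^{-1}\circ\iota_T&\text{if $T$ is a border child,}\\
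P_S\circ\iota_S^{-1}\circ\iota_T\circ R&\text{if $T$ is an inner child.}
\end{cases}$$
Define $g_n$ by $g_n\circ\iota_T=\iota_S\circ A_T$. These formulas are
consistent within $S$ because $R$ fixes $\partial I$ pointwise. They are
consistent between adjacent squares of $\D_{n-1}$ because both use the same
profile. Thus $g_n$ is a bi-Lipschitz homeomorphism of $\Sigma$ that preserves
each square of $\D_{n-1}$.

Call a pair $(T,x)$, with $x\in I$, {\it bad} if $T$ is an inner child and
$t(x)\leq\theta$, and {\it good} otherwise. We record three properties, the
first two of which hold for almost every $x$.
\begin{enumerate}
\item[(a)] If $(T,x)$ is good, the singular values of $\nabla A_T(x)$ lie in
$[a(T),1/4]$. Indeed, they are $1/4$ and $u_i$ for a border child, and both
equal $\bar a(T)/(1-2\theta)$ for an inner child.
\item[(b)] If $(T,x)$ is bad, they lie in $[1/L,\;L\theta/\max(t(x),\tau)]$.
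This follows from (\ref{collar}).
\item[(c)] If $t(A_T(x))<1/4$, then $T$ is a border child and
$t(x)\leq4\,t(A_T(x))$. Indeed, suppose that the side nearest to $A_T(x)$ is
the bottom one. By (\ref{row}), $T$ is in the bottom row, and $A_T$ divides the
second coordinate by $4$.
\end{enumerate}

\noindent{\it Step 4: composition.}
Set $H_n=g_1\circ\cdots\circ g_n$. For $S\in\D_n$ with ancestors
$S_0\supset\cdots\supset S_n=S$, we have
$$H_n\circ\iota_S=\iota_{S_0}\circ A_{S_1}\circ\cdots\circ A_{S_n}.$$
Given $x\in I$, put $x_n=x$ and $x_{k-1}=A_{S_k}(x_k)$. All maps involved are
bi-Lipschitz. So for almost every $x$ the chain rule applies, and (a), (b) hold
for all the pairs $(S_k,x_k)$. Fix such an $x$, and call the index $k$ good or
bad according to the pair $(S_k,x_k)$. Write $L_k,\theta_k,\tau_k$ for the
constants attached to $b_k$.

Suppose that $k$ is bad. Let $t_k=\max(t(x_k),\tau_k)\leq\theta_k$, and let
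$m_k$ be the smallest integer such that $4^{m_k}t_k\geq1/4$. Applying (c)
repeatedly shows that all indices $j\leq n$ with $k<j\leq k+m_k$ are good. We
call $\{k,\ldots,\min(k+m_k,n)\}$ a {\it block}, and say that it is
{\it complete} if $k+m_k\leq n$. Distinct blocks are disjoint, and at most one
is incomplete. A block has at most $1+\log_4(1/\tau_k)\leq\Gamma(b_n)$
elements.

We first bound the smaller singular value. Since
$4^{m_k}\geq1/(4\theta_k)=4L_k^2$, we have $L_k\leq2^{m_k}$. The product of the
numbers $L_k$ over all bad indices is thus at most $2^n\Gamma(b_n)$. By (a) and
(b), the singular values of $\nabla(H_n\circ\iota_S)(x)$ are at least
$2^{-n}\Gamma(b_n)^{-1}a^*(S)$. This proves (i).

We next bound the norm. A complete block contributes a factor at most
$$\frac{L_k\theta_k}{t_k}\,4^{-m_k}\leq4L_k\theta_k\leq\frac14 .$$
An index outside all blocks also contributes at most $1/4$, and an incomplete
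block contributes at most $\Gamma(b_n)$. The blocks and the remaining
singletons partition $\{1,\ldots,n\}$ into at least $n/\Gamma(b_n)$ sets. Hence
$H_n\circ\iota_S$ is Lipschitz with constant $\Gamma(b_n)4^{1-n/\Gamma(b_n)}$,
and
\begin{equation}\label{mesh}
\max_{S\in\D_n}\diam H_n(S)\leq\varepsilon_n
:=\sqrt2\;\Gamma(b_n)\,4^{1-n/\Gamma(b_n)}\longrightarrow0 .
\end{equation}

\noindent{\it Step 5: the limit.}
For $m>n$, the map $g_{n+1}\circ\cdots\circ g_m$ preserves each square of
$\D_n$. Therefore $|H_m(x)-H_n(x)|\leq\varepsilon_n$ and
$|H_m^{-1}(y)-H_n^{-1}(y)|\leq\sqrt2\,\ell_n$ for all $x,y$. Both $(H_n)$ and
$(H_n^{-1})$ converge uniformly, so their limits are mutually inverse
homeomorphisms $H$ and $H^{-1}$, and (ii) holds. Moreover $H(S)\subset H_n(S)$
for $S\in\D_n$. If $|x-x'|<\ell_n$, then $x$ and $x'$ lie in intersecting
squares of $\D_n$, and so $|H(x)-H(x')|\leq2\varepsilon_n$. When $(b_n)$ is
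constant, $(\ell_n)$ and $(\varepsilon_n)$ are geometric sequences, and (iii)
follows.
\cq

We now look for suitable weights. The second condition in (\ref{adm}) is
restrictive along the grid lines, so we put the grid in a random position. For
a rotation $O$ of $\sphere^2$, let $F_O=F\circ O\circ\pi$. For $n\geq1$ and
$S\in\D_n$ with center $z_S$, set
$$\omega(S)=\diam F_O\big(B(z_S,5\ell_{n-1})\big).$$
Set $\omega(S)=0$ for $S\in\D_0$, and let $K=4/\kappa$.

\begin{lemma}\label{weights}
Suppose that $(H_q)$ holds with the exponent $\delta$, and that
\begin{equation}\label{series}
\sum_{n\geq1}(5K)^n\,b_n\,\ell_{n-1}^{\delta/2}<\infty .
\end{equation}
Then, for Haar-almost every $O$, there are numbers $s(S)\in\,]0,\infty[$ such
that for all $n\geq0$ and $S\in\D_n$ we have $s(S)\geq K^n\omega(S)^{q/2}$ and
\begin{equation}\label{super}
s(S)\geq\Big(\sum_{T\ {\rm inner}}s(T)^2\Big)^{1/2}
+\sum_{T\ {\rm border}}s(T),
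\end{equation}
where the sums run over children of $S$.
\end{lemma}

\dem
Let $O$ be uniformly distributed, and let $\|\cdot\|_2$ be the corresponding
$L^2$ norm. For $S\in\D_n$, put $v(S)=K^n\omega(S)^{q/2}+\ell_n^2$. The point
$O(\pi(z_S))$ has law $\sigma$, so $(H_q)$ gives, for $n\geq1$,
$$\|v(S)\|_2\leq CK^n\ell_{n-1}^{1+\delta/2}+\ell_n^2=\eta_n\ell_n,\qquad
\eta_n:=CK^nb_n\ell_{n-1}^{\delta/2}+\ell_n .$$
Set $\eta_0=1$. By (\ref{series}) and the bound $\ell_n\leq6^{-n}$, the series
$\sum5^n\eta_n$ converges.

Fix $N$. Let $s^N(S)=0$ for squares of generation larger than $N$. For the
other squares, define $s^N$ by backward induction:
$$s^N(S)=v(S)+\Big(\sum_{T\ {\rm inner}}s^N(T)^2\Big)^{1/2}
+\sum_{T\ {\rm border}}s^N(T).$$
Let $p_n=\ell_n^{-1}\max_{S\in\D_n}\|s^N(S)\|_2$. A square of $\D_n$ has at
most $b_{n+1}^2$ inner children and at most $4b_{n+1}$ border children. The
triangle inequality in $L^2$ therefore gives $p_n\leq\eta_n+5p_{n+1}$, whence
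$p_n\leq\sum_{j\geq n}5^{j-n}\eta_j$ uniformly in $N$. As $N\to\infty$,
$s^N(S)$ increases to a limit $s(S)$, which is almost surely finite and has the
required properties.
\cq

\noindent{\bf Proof of Theorem \ref{change}.}
In case (i), take $b_n=b$ with $b\geq6$ and $b^{\delta/2}>5K$. Then
(\ref{series}) holds, and we fix $O$ and $s$ as in Lemma \ref{weights}.

In case (ii), let $b_n$ be the largest integer $b\in[6,n+5]$ such that
$\Gamma(b)\leq\Gamma(6)\sqrt n$. Then $b_n\to\infty$, so $\ell_n$ decays faster
than any exponential and (\ref{series}) holds for every $\delta>0$. Fix a
rotation $O$ for which Lemma \ref{weights} provides a family $s_j$ for every
$q_j$, and put
$$s=\sum_{j\geq1}2^{-j}\,\frac{s_j}{\max_{S\in\D_0}s_j(S)} .$$
By (\ref{super}), $s_j$ is largest on $\D_0$, so this sum is finite. By
Minkowski's inequality, $s$ again satisfies (\ref{super}).

From now on, $q$ is the exponent of case (i), or any one of the $q_j$ in case
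(ii), and constants may depend on it. In both cases
$s(S)\geq cK^n\omega(S)^{q/2}$ for $S\in\D_n$. For a child $T$ of $S$, define
$a(T)=\kappa\,s(T)/s(S)$. This family is admissible by (\ref{super}), and in
case (ii) it does not depend on $j$. For $S\in\D_n$ with $n\geq1$,
\begin{equation}\label{room}
w(S):=4^{-n}a^*(S)=K^{-n}\,\frac{s(S)}{s(S_0)}\geq c\,\omega(S)^{q/2}.
\end{equation}
Let $H_n$ and $H$ be given by Proposition \ref{construction}. We claim that
$F_O\circ H^{-1}$ is $2/q$-H\"older.

Let $y\neq y'$ be points of $\Sigma$, and set $x=H^{-1}(y)$ and
$x'=H^{-1}(y')$. Since $\diam\Sigma\leq4$, there is $n\geq1$ such that
$4\ell_n<|x-x'|\leq4\ell_{n-1}$. Let $z=H_n^{-1}(y)$ and $z'=H_n^{-1}(y')$. By
Proposition \ref{construction}(ii), $|z-z'|\geq(4-2\sqrt2)\ell_n\geq\ell_n$.
Thus the Lipschitz function
$$\chi=\min\big(|H_n^{-1}(\cdot)-z|,\,\ell_n\big)$$
satisfies $\chi(y)=0$ and $\chi(y')=\ell_n$.

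Among the squares of $\D_n$ that meet $B(z,\ell_n)$, let $S$ be one for which
$w(S)$ is minimal. If $S'\in\D_n$ does not meet this ball, $\chi$ is constant
on $H_n(S')$. If it does, Proposition \ref{construction}(i) gives
$|\nabla\chi|\leq C\ell_n/w(S)$ almost everywhere on $H_n(S')$. Hence $\chi$ is
Lipschitz on $\Sigma$ with constant $C\ell_n/w(S)$, and it follows that
$w(S)\leq C|y-y'|$.

Finally, $|z_S-x|<4\ell_n<\ell_{n-1}$, so both $x$ and $x'$ lie in
$B(z_S,5\ell_{n-1})$. By (\ref{room}),
$$d\big(F_O(x),F_O(x')\big)^{q/2}\leq\omega(S)^{q/2}\leq C\,w(S)
\leq C\,|y-y'| .$$
This proves the claim. The homeomorphism
$G=O\circ\pi\circ H^{-1}\circ\pi^{-1}$ has the desired properties. In case (i),
its inverse is H\"older by Proposition \ref{construction}(iii).
\cq

\section{Proof of the main theorems}

Fix $\gamma\in\,]0,2[$. Let $d_\gamma>2$ be the dimension of $\gamma$-LQG (see
\cite[Section 1.2]{DFGPS}); one has $d_{\sqrt{8/3}}=4$. Set
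$$Q=\frac2\gamma+\frac\gamma2,\qquad\xi=\frac\gamma{d_\gamma},\qquad
\lambda=Q-\gamma>0 .$$
Let $h$ be a whole-plane Gaussian free field. We write $h_r(z)$ for its average
on the circle $\partial B(z,r)$, and normalize it by $h_1(0)=0$. Modulo
additive constants, its law is invariant under complex affine maps and under
$z\mapsto1/z$. For fixed $z$, the process $t\mapsto h_{e^{-t}}(z)-h_1(z)$ is a
standard two-sided Brownian motion, independent of the field
$h-h_{|\cdot-z|}(z)$.

The field $h$ determines an area measure $\mu_h$ \cite{DS}, and a length metric
$D_h$ that induces the usual topology of $\CC$ \cite{DDDF,GM1}. We use the
following known properties.
\begin{enumerate}
\item[(P1)] Areas and lengths of paths in an open set are determined by the
restriction of the field to that set. Adding a continuous function $f$ to the
field multiplies the area element by $e^{\gamma f}$ and the length element by
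$e^{\xi f}$. For a conformal map $\phi$, the areas and lengths defined by
$h\circ\phi+Q\log|\phi'|$ are a.s.\ the pullbacks under $\phi$ of those defined
by $h$ \cite{DS,GM1,GM2}.
\item[(P2)] Let $\Delta(z,r)$ be the $D_h$-diameter of the closure of $B(z,r)$,
when only paths in $B(z,2r)$ are allowed. Then $E[\Delta(0,1/2)^q]<\infty$ for
$q<4d_\gamma/\gamma^2$ \cite[Theorem 1.8]{DFGPS}. The $\mu_h$-measure of a
compact set has finite moments of all positive orders less than $4/\gamma^2$
\cite[Theorem 2.11]{RV}.
\item[(P3)] Almost surely, on each compact subset of $\CC$, the identity map
from the metric $D_h$ to the Euclidean metric is H\"older
\cite[Theorem 1.7]{DFGPS}.
\end{enumerate}

We recall the LQG sphere of \cite{DMS}, in the form given in
\cite[Section 2.1]{AHS}. Let $(X_t)_{t\geq0}$ and $(X_{-t})_{t\geq0}$ be
Brownian motions with drift $-\lambda$, started from $0$ and conditioned to
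stay negative, independent of each other and of $h$. Such a process has the law
of a Brownian motion with drift $-\lambda$ seen from its last zero. On
$\CC\setminus\{0\}$, define
$$\Phi=h+f,\qquad\text{where }f(z)=X_t+Qt-h_{e^{-t}}(0)\ \text{ for }
|z|=e^{-t}.$$
Let $\mu$ and $D$ be the area measure and the length metric of $\Phi$ on
$\CC\setminus\{0\}$. The measure $\mu$ is finite and nonzero. The metric $D$
extends to a metric on $\widehat\CC=\CC\cup\{\infty\}$ with the usual topology
(this also follows from (\ref{pole}) below). By (P1), the law of $(D,\mu)$ is
invariant under $z\mapsto1/z$.

The infinite measure on $\gamma$-LQG spheres is the law of the surface defined
by $\Phi+{\bf c}$, where ${\bf c}$ is an independent constant sampled from a
multiple of $e^{-2\lambda{\bf c}}d{\bf c}$. The unit area sphere is obtained by
conditioning on the total area. Its law is thus that of $(\widehat\CC,D,\mu)$,
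rescaled to have area $1$ and weighted by a power of $\mu(\widehat\CC)$. Two
more facts will be needed.
\begin{enumerate}
\item[(P4)] Under the infinite measure, given the unmarked surface, the marked
points $0$ and $\infty$ are independent samples from the normalized area
measure \cite[Proposition A.13]{DMS}.
\item[(P5)] For $\gamma=\sqrt{8/3}$, the unit area sphere has the law of the
Brownian sphere, up to a deterministic factor in the metric (\cite{MS},
together with the uniqueness of the LQG metric \cite{GM1}).
\end{enumerate}

The assertions of Theorems \ref{main} and \ref{lqg} are unaffected when the
metric is multiplied by a constant, even a random one. It is therefore enough
to prove them for $(\widehat\CC,D)$. Let $F:\sphere^2\to(\widehat\CC,D)$ be the
stereographic projection, and write $B_D(x,r)$ for the balls of $D$.

\begin{lemma}\label{regularity}
Let $d_\gamma<q<4d_\gamma/\gamma^2$. Almost surely, $F$ satisfies $(H_q)$ and
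$F^{-1}$ is H\"older.
\end{lemma}

\begin{lemma}\label{density}
Almost surely, for $\mu$-almost every $x$,
$$\liminf_{r\to0}\;r^{-d_\gamma}\mu(B_D(x,r))=0 .$$
\end{lemma}

These lemmas are proved in Section 4.

\medskip\noindent{\bf Proof of Theorems \ref{lqg} and \ref{main}.}
Choose a sequence $(q_j)$ in $]d_\gamma,4d_\gamma/\gamma^2[$ that decreases to
$d_\gamma$. Almost surely, the conclusion of Lemma \ref{regularity} holds for
all $q_j$. Theorem \ref{change}(ii) then gives a homeomorphism $F\circ G$ which
is $\alpha$-H\"older for every $\alpha<2/d_\gamma$. Given $\alpha<2/d_\gamma$,
Theorem \ref{change}(i), applied with some $q_j\leq2/\alpha$, gives an
$\alpha$-H\"older homeomorphism $F\circ G$ whose inverse $G^{-1}\circ F^{-1}$
is H\"older. This proves the first two assertions.

For the third, suppose that $\varphi:\sphere^2\to\widehat\CC$ is onto and that
$D(\varphi(y),\varphi(y'))\leq M|y-y'|^{2/d_\gamma}$ for all $y,y'$, with
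$M\geq1$. For $r\leq1$, the preimage of $B_D(x,r)$ contains a ball of radius
$(r/M)^{d_\gamma/2}$, whose $\sigma$-measure is $(r/M)^{d_\gamma}/4$. So every
family of disjoint balls $B_D(x_i,r_i)$ with $r_i\leq1$ satisfies
$\sum_ir_i^{d_\gamma}\leq4M^{d_\gamma}$.

Let $\varepsilon>0$. By Lemma \ref{density}, for $\mu$-almost every $x$ there
is $r_x\in\,]0,1]$ such that $\mu(B_D(x,5r_x))\leq\varepsilon r_x^{d_\gamma}$.
By the $5r$-covering lemma, we can select disjoint balls among the $B_D(x,r_x)$
whose fivefold enlargements cover all these points. Hence
$\mu(\widehat\CC)\leq4M^{d_\gamma}\varepsilon$, which is false for small
$\varepsilon$.

Theorem \ref{lqg} is proved. Theorem \ref{main} is the case
$\gamma=\sqrt{8/3}$, by (P5) and \cite{L13}.
\cq

Let ${\rm Vol}$ be the volume measure of ${\bf m}_\infty$, which has total mass
$1$. It is known (see \cite[Section 3.5]{L14}) that almost surely, for every
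$\varepsilon>0$, there is a constant $C$ such that
\begin{equation}\label{volume}
{\rm Vol}(B(x,r))\leq Cr^{4-\varepsilon}\qquad
\text{for all }x\in{\bf m}_\infty\text{ and }r\in\,]0,1].
\end{equation}

\noindent{\bf Proof of Corollary \ref{grid}.}
Draw ${\cal G}_N$ on $\Sigma$, and take its image under $\varphi\circ\pi$, with
$\varphi$ as in Theorem \ref{main}(i). This gives the first assertion. For the
second, the closure of some set of the covering has volume at least $1/(6N^2)$,
and we apply (\ref{volume}).
\cq

One might expect the best parametrizations to preserve volume. The next
statement shows that they cannot.

\begin{proposition}
Almost surely, every $\alpha$-H\"older homeomorphism
$\varphi:\sphere^2\to{\bf m}_\infty$ that maps $\sigma$ to ${\rm Vol}$ has
$\alpha\leq1/3$.
\end{proposition}

\dem
Let $x\in{\bf m}_\infty$ and $0<r\leq1/2$. Let $Z$ be the preimage of the
closed ball of center $x$ and radius $r$. It is connected, because
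${\bf m}_\infty$ is a geodesic space. Its neighborhood of radius
$u=cr^{1/\alpha}$ is contained in $\varphi^{-1}(B(x,2r))$, if $c\leq1$ is a
small enough constant depending on $\varphi$. By connectedness, this
neighborhood contains at least $\diam(Z)/(2u)$ disjoint balls of radius $u$, so
its measure is at least $u\diam(Z)/8$. Now (\ref{volume}) gives
$\diam Z\leq Cr^{4-\varepsilon-1/\alpha}$. If $\alpha>1/3$, it follows that
$\varphi^{-1}$ is H\"older with an exponent larger than $1$. It is then
constant along geodesics, which is impossible.
\cq

\section{Proof of the two estimates}

We keep the notation of Section 3. Balls $B(z,r)$ are now Euclidean disks. In
almost sure bounds, constants may be random. For $s\in\RR$, let
$${\cal A}_s=\{z\in\CC:e^{-s-1}\leq|z|\leq e^{-s}\}.$$

\noindent{\bf Proof of Lemma \ref{regularity}.}
For $0<|z|\leq1$ and $0<r\leq|z|/4$, set
$$Y(z,r)=|z|^{-\xi Q}\,e^{-\xi h_{|z|/2}(z)}\,\Delta(z,r).$$
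By (P1), we can write $\Delta(z,r)=(2r)^{\xi Q}e^{\xi h_{2r}(z)}\Delta'$, where
$\Delta'$ has the law of $\Delta(0,1/2)$ and is determined by the restriction
of $h-h_{2r}(z)$ to $B(z,2r)$. In particular, $\Delta'$ is independent of
$h_{2r}(z)-h_{|z|/2}(z)$, which is a centered Gaussian variable with variance
$\log(|z|/(4r))$. By (P2),
\begin{equation}\label{moment}
E[Y(z,r)^q]=C\,(r/|z|)^{\zeta},\qquad\zeta=\xi Qq-\frac{\xi^2q^2}2 .
\end{equation}
Our assumption on $q$ reads $\gamma<\xi q<4/\gamma$, and so
$$\zeta-2=\frac12\,(\xi q-\gamma)\Big(\frac4\gamma-\xi q\Big)>0 .$$

We next compare $D$ with $D_h$. As $t\to\infty$, we have $X_t/t\to-\lambda$ and
$h_{e^{-t}}(0)/t\to0$ almost surely. Hence
\begin{equation}\label{log}
f(z)=(\gamma+o(1))\log(1/|z|)\qquad\text{as }z\to0 .
\end{equation}
The variables $\sup_{z\in{\cal A}_k}|h_{|z|/2}(z)-h_{e^{-k}}(0)|$, for
$k=0,1,\ldots$, all have the same law. They are integrable, being suprema of
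continuous Gaussian processes on compact sets. By the Borel--Cantelli lemma
they are $o(k)$, and so $h_{|z|/2}(z)=o(\log(1/|z|))$. By (P1), the
$D$-diameter of $B(z,r)$ is at most
$\Delta(z,r)\exp(\xi\sup_{B(z,|z|/2)}f)$. Set $\eta=\xi\lambda/2$. We conclude
that almost surely
\begin{equation}\label{compare}
\diam_DB(z,r)\leq C\,|z|^\eta\,Y(z,r)\qquad
\text{for all }0<|z|\leq1,\ 0<r\leq|z|/4 .
\end{equation}

Choose $z_1,\ldots,z_p\in{\cal A}_0$ such that the disks $B(z_i,|z_i|/4)$ cover
${\cal A}_0$. By (\ref{moment}) and the Borel--Cantelli lemma,
$Y(e^{-k}z_i,e^{-k}|z_i|/4)\leq k$ for all $i$ and all large $k$. Since
${\cal A}_k$ is connected, (\ref{compare}) gives
$\diam_D{\cal A}_k=O(ke^{-\eta k})$. Summing over $k$, we get
\begin{equation}\label{pole}
\diam_DB(0,r)=O(r^{\eta/2})\qquad\text{as }r\to0 .
\end{equation}

Now fix $\delta>0$ with $2\delta<\min(\zeta-2,\eta q)$, and for $r<1/4$ let
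$$J(r)=\int_{4r\leq|z|\leq1}|z|^{\eta q}\,Y(z,r)^q\,dz ,$$
where $dz$ is planar Lebesgue measure. By (\ref{moment}),
$$E[J(r)]\leq Cr^{2+2\delta}\int_{|z|\leq1}|z|^{\eta q-2-2\delta}\,dz
\leq Cr^{2+2\delta}.$$
Thus, almost surely, $J(r)=O(r^{2+\delta})$ along the sequence $r=2^{-n}$. We
use (\ref{compare}) when $|z|\geq4r$, and (\ref{pole}) when $|z|<4r$, to obtain
$$\int_{|z|\leq1}\big(\diam_DB(z,r)\big)^q\,dz
\leq CJ(r)+Cr^{2+\eta q/2}=O(r^{2+\delta})$$
along this sequence. By monotonicity, the left-hand side is $O(r^{2+\delta})$
as $r\to0$ without restriction. Stereographic projection is bi-Lipschitz near a
closed hemisphere, and the other hemisphere is handled by the symmetry
$z\mapsto1/z$. This proves the bound in $(H_q)$ for small $r$. For the other
values of $r$ it holds because $D$ is bounded.

It remains to consider $F^{-1}$. By (\ref{log}), $f$ is bounded below on
$\{0<|z|\leq3\}$. A path joining two points $z,z'$ of $B(0,2)$ either stays in
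$B(0,3)$ or crosses the annulus between the two circles. Therefore
$$D(z,z')\geq
c\,\min\big\{D_h(z,z'),\,D_h(\partial B(0,2),\partial B(0,3))\big\}.$$
By (P3), $F^{-1}$ is H\"older on $B(0,2)$. By symmetry, it is also H\"older on
$\{|z|>1/2\}\cup\{\infty\}$. These two open sets cover the compact space
$(\widehat\CC,D)$, so $F^{-1}$ is H\"older.
\cq

\noindent{\bf Proof of Lemma \ref{density}.}
The property in question is unchanged when a constant is added to the field. By
(P4), it is thus enough to prove it almost surely for $x=0$. We do so by
finding long tubes around $0$, in which length and area both grow linearly.

Let $\Psi$ be the field $\Phi-X_{\log(1/|\cdot|)}$, which is a function of $h$
alone. Let $M_s$ be the $\Psi$-area of ${\cal A}_s$, and let $W_s$ be the
infimum of the $\Psi$-lengths of paths joining the two boundary circles of
${\cal A}_s$. For every $s$, the field $\Psi(e^{-s}\,\cdot)-Qs$ has the same
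law as $\Psi$. By (P1), the process $(M_s,W_s)_{s\in\RR}$ is stationary. We
have $W_0>0$ almost surely. Also $E[M_0]<\infty$, by (P2) and H\"older's
inequality, since the supremum of $\Psi-h$ on ${\cal A}_0$ has Gaussian tails.

We may assume that $X_t=\widetilde X_{g+t}$ for $t\geq0$, where $\widetilde X$
is a Brownian motion with drift $-\lambda$, independent of $h$, and $g$ is its
last zero. For integers $n\geq1$ and $k\geq0$, consider the event
$$|\widetilde X_{k+t}-\widetilde X_k|\leq1\ \text{ for }0\leq t\leq n,\qquad
\widetilde X_{k+t}-\widetilde X_k\leq2-\frac\lambda2(t-n)\ \text{ for }t\geq n .$$
Its probability is positive and does not depend on $k$. The increments of
$\widetilde X$ are ergodic, so this event almost surely occurs for infinitely
many $k$. Let $k_n$ be the first such integer with $k_n\geq g+n$, and put
$T_n=k_n-g\geq n$. Define
$$U_n=\sum_{j\geq0}e^{-\gamma\lambda(j-n)^+/2}M_{T_n+j},\qquad
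V_n=\sum_{j=0}^{n-1}W_{T_n+j},\qquad r_n=e^{\xi(X_{T_n}-1)}V_n .$$

A path that crosses all the annuli ${\cal A}_{T_n+j}$ with $0\leq j<n$ has
$D$-length at least $r_n$. Hence $B_D(0,r_n)\subset B(0,e^{-T_n})$, and in
particular $r_n\to0$. The choice of $T_n$ also gives
$\mu(B(0,e^{-T_n}))\leq e^{\gamma(X_{T_n}+2)}U_n$. Since $\xi d_\gamma=\gamma$,
\begin{equation}\label{ratio}
r_n^{-d_\gamma}\mu(B_D(0,r_n))\leq e^{3\gamma}\,U_n\,V_n^{-d_\gamma}.
\end{equation}

The time $T_n$ is independent of $h$. By stationarity, $E[U_n]\leq Cn$. If
$V_n\leq\varepsilon n/2$, then at least half of the terms of $V_n$ are at most
$\varepsilon$, so Markov's inequality gives
$$P(V_n\leq\varepsilon n/2)\leq2P(W_0\leq\varepsilon).$$
Thus the sequences $U_n/n$ and $n/V_n$ are tight. Since $d_\gamma>1$, the
right-hand side of (\ref{ratio}) tends to $0$ in probability, and hence almost
surely along a subsequence. The lemma follows.
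\cq

\begin{thebibliography}{99}\small

\bibitem{AHS} M. Ang, N. Holden, X. Sun, The SLE loop via conformal welding of
quantum disks. {\it Electron. J. Probab.} 28 (2023); arXiv:2205.05074.

\bibitem{BP} M. Badger, K. Palmer, Space-filling surfaces: sharp H\"older
continuous parameterizations from squares to cubes. arXiv:2608.21246.

\bibitem{BS} M. Badger, R. Schul, Square packings and rectifiable doubling
measures. arXiv:2309.01283.

\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap, H. Falconet, Tightness of
Liouville first passage percolation for $\gamma\in(0,2)$. {\it Publ. Math.
IH\'ES} 132 (2020).

\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, Weak
LQG metrics and Liouville first passage percolation. {\it Probab. Theory
Related Fields} 178 (2020); arXiv:1905.00380.

\bibitem{DMS} B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity
as a mating of trees. {\it Ast\'erisque} 427 (2021).

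\bibitem{DS} B. Duplantier, S. Sheffield, Liouville quantum gravity and KPZ.
{\it Invent. Math.} 185 (2011).

\bibitem{GM1} E. Gwynne, J. Miller, Existence and uniqueness of the Liouville
quantum gravity metric for $\gamma\in(0,2)$. {\it Invent. Math.} 223 (2021).

\bibitem{GM2} E. Gwynne, J. Miller, Conformal covariance of the Liouville
quantum gravity metric for $\gamma\in(0,2)$. {\it Ann. Inst. H. Poincar\'e
Probab. Stat.} 57 (2021).

\bibitem{L07} J.-F. Le Gall, The topological structure of scaling limits of
large planar maps. {\it Invent. Math.} 169 (2007).

\bibitem{L13} J.-F. Le Gall, Uniqueness and universality of the Brownian map.
{\it Ann. Probab.} 41 (2013).

\bibitem{L14} J.-F. Le Gall, Random geometry on the sphere. {\it Proceedings of
the ICM}, Seoul (2014); arXiv:1403.7943.

\bibitem{LP} J.-F. Le Gall, F. Paulin, Scaling limits of bipartite planar maps
are homeomorphic to the 2-sphere. {\it Geom. Funct. Anal.} 18 (2008).

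\bibitem{Lei} C. E. Leiserson, Area-efficient graph layouts (for VLSI).
{\it 21st Symposium on Foundations of Computer Science} (1980).

\bibitem{Mi08} G. Miermont, On the sphericity of scaling limits of random
planar quadrangulations. {\it Electron. Commun. Probab.} 13 (2008).

\bibitem{Mi13} G. Miermont, The Brownian map is the scaling limit of uniform
random plane quadrangulations. {\it Acta Math.} 210 (2013).

\bibitem{MS} J. Miller, S. Sheffield, Liouville quantum gravity and the
Brownian map II: geodesics and continuity of the embedding. {\it Ann. Probab.}
49 (2021).

\bibitem{MT} J. Miller, Y. Tian, The conformal dimension of the Brownian sphere
is two. arXiv:2603.24473.

\bibitem{RV} R. Rhodes, V. Vargas, Gaussian multiplicative chaos and
applications: a review. {\it Probab. Surv.} 11 (2014).

\bibitem{Sh} E. V. Shchepin, On space-filling surfaces. arXiv:2610.36766.

\bibitem{Tr} S. Troscheit, On quasisymmetric embeddings of the Brownian map and
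continuum trees. {\it Probab. Theory Related Fields} 179 (2021).

\bibitem{Val} L. G. Valiant, Universality considerations in VLSI circuits.
{\it IEEE Trans. Comput.} 30 (1981).

\end{thebibliography}

\end{document}
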